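\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\erfc}{erfc}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}
\title{Bulk and edge universality for eigenvector overlaps\\ in the single ring theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=U\Sigma V$, where $U,V$ are independent Haar unitary matrices and $\Sigma$ is deterministic. We find the large $N$ limits of the mean overlaps of the left and right eigenvectors of $X$, on the scale of the eigenvalue spacing. In the bulk, the diagonal overlap obeys the formula predicted by Belinschi, Nowak, Speicher and Tarnowski. The off-diagonal overlap converges to the Chalker--Mehlig function of the Ginibre ensemble, as conjectured by Nowak and Tarnowski. Both overlaps also have universal limits at the edge. We assume only that the singular values are positive and bounded, and that their limiting distribution is not a point mass. The proof rests on exact formulas built from contour integrals, which we evaluate by steepest descent. The results extend to bi-unitarily invariant matrices with random singular values, including products of Ginibre matrices.
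\end{abstract}

\section{Introduction and statement of the main results}

\subsection{Eigenvectors of single ring matrices}

The eigenvectors of a non-normal matrix are not orthogonal. This governs the sensitivity of its eigenvalues to perturbations and the transient growth of the linear dynamics it generates. Suppose that the eigenvalues $z_1,\dots,z_N$ are simple, with right (column) eigenvectors $R_i$ and left (row) eigenvectors $L_i$ such that $L_iR_j=\delta_{ij}$. Chalker and Mehlig \cite{CM} proposed to study the overlaps
\begin{equation}
O_{ij}=(L_iL_j^*)(R_j^*R_i).
\end{equation}
The diagonal overlap $O_{ii}$ is the squared condition number of $z_i$.

We consider
\begin{equation}\label{model}
X=U\Sigma V,\qquad \Sigma=\mathrm{diag}(\sqrt{a_1},\dots,\sqrt{a_N}),
\end{equation}
where $U,V$ are independent Haar unitary matrices. We assume that $0<a_i\le K$ for a constant $K$, and that $\mu_N=N^{-1}\sum_i\delta_{a_i}$ converges weakly to a measure $\mu$ that is not a point mass. No regularity of $\mu$ is required.

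The eigenvalues of $X$ are almost surely simple. By the single ring theorem they fill an annulus. This was predicted in \cite{FZ} and proved in \cite{GKZ,RV}, and it holds down to the optimal local scale \cite{BES}.

\subsection{The overlap functions and their conjectured limits}

The mean overlap functions $\cO_1,\cO_2$ are defined by
\begin{equation}
\E\sum_iO_{ii}f(z_i)=\int\cO_1(z)f(z)\ud^2z,\qquad
\E\sum_{i\ne j}O_{ij}f(z_i,z_j)=\iint\cO_2(z,z')f(z,z')\ud^2z\ud^2z'.
\end{equation}
We use the versions of these densities given by \eqref{O1} and \eqref{O2} below.

For the complex Ginibre ensemble, their limits were found in \cite{CM} and studied rigorously in \cite{WS,Fy,BD,ATTZ}. Dubach \cite{Du} treated overlaps in the spherical and truncated unitary ensembles. These works use the explicit densities of those ensembles. For matrices with independent entries, bounds on the overlaps were obtained in \cite{CEHS,CEX}, and Osman \cite{Os} proved universality for the law of the diagonal overlap.

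There are two predictions for general bi-unitarily invariant matrices. Belinschi, Nowak, Speicher and Tarnowski \cite{BNST} obtained
\[
\cO_1(z)\approx N^2\,\frac{F(|z|)(1-F(|z|))}{\pi|z|^2},
\]
where $F$ is the limiting radial distribution function of the eigenvalues. Their calculation lets $N\to\infty$ in a regularized resolvent before removing the regularization. Nowak and Tarnowski \cite{NT} computed $\cO_2$ at macroscopic separation by planar diagrams. They conjectured that at microscopic separation it has the Chalker--Mehlig form throughout this class, and that a second universal regime occurs at the rim.

To our knowledge, the microscopic limit of $\cO_2$ has so far been proved only for exactly solvable ensembles. We prove both bulk predictions and identify the universal edge limits.

\subsection{Limiting mean density}

For $\alpha\in(\mu(\{0\}),1]$, let $r=r(\alpha)>0$ be the unique solution of
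\begin{equation}\label{para}
\int\frac{a-r}{\alpha r+(1-\alpha)a}\ud\mu(a)=0.
\end{equation}
Implicit differentiation gives
\begin{equation}\label{sigma}
\sigma^2:=\frac{r'(\alpha)}{r(\alpha)}=\frac{\Xi}{r^2-\alpha(1-\alpha)\Xi}>0,\qquad
\Xi:=\int\Big(\frac{r(a-r)}{\alpha r+(1-\alpha)a}\Big)^2\ud\mu(a).
\end{equation}
Thus $r(\alpha)$ increases from $(\int a^{-1}\ud\mu)^{-1}$ to $\int a\ud\mu$. These are the squared radii of the ring. By the Haagerup--Larsen formula \cite{HL}, $\alpha=F(\sqrt{r(\alpha)})$, so the limiting eigenvalue density at $|z|^2=r(\alpha)$ is
\begin{equation}
\rho=\frac1{\pi r\sigma^2}.
\end{equation}
At $\alpha=1$, the number $\sigma^2$ is the variance of $\mu$ divided by its squared mean.

\subsection{Statement of the main results}

Around a reference point $z_0$ we use the local coordinates
\begin{equation}\label{coord}
z_i=z_0\exp\big(\sigma\zeta_i/\sqrt N\big),\qquad i=1,2.
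\end{equation}
Then $|\zeta_1-\zeta_2|^2\sim\pi\rho N|z_1-z_2|^2$.

\begin{thm}[Bulk universality]\label{thm:bulk}
Let $|z_0|^2=r(\alpha)$ with $\mu(\{0\})<\alpha<1$. Uniformly for $\zeta_1,\zeta_2$ in compact subsets of $\mathbb C$,
\begin{align}
\lim_{N\to\infty}N^{-2}\cO_1(z_1)&=\frac{\alpha(1-\alpha)}{\pi|z_0|^2},\\
\lim_{N\to\infty}N^{-3}\cO_2(z_1,z_2)&=-\rho\,\frac{\alpha(1-\alpha)}{\pi|z_0|^2}\,
\frac{1-(1+|\zeta_1-\zeta_2|^2)e^{-|\zeta_1-\zeta_2|^2}}{|\zeta_1-\zeta_2|^4}.
\end{align}
The last fraction is understood as $1/2$ when $\zeta_1=\zeta_2$.
\end{thm}

To describe the edge, put
\[
I(\zeta_1,\zeta_2;s,s')=\int_0^1u\,e^{-\zeta_1(us+(1-u)s')-\zeta_2((1-u)s+us')}\ud u .
\]
For an interval $\cJ$ and a function $\ell$ on it, define
\begin{multline}\label{Psi}
\Psi_{\cJ,\ell}(\zeta_1,\zeta_2)=\frac{e^{-2(\Re\zeta_1)^2-2(\Re\zeta_2)^2}}{2\pi}\\
\times\iint_{\cJ^2}\ell(s)(s-s')^2e^{-(s^2+s'^2)/2}\,
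I(\zeta_1,\zeta_2;s,s')\,\overline{I(\zeta_2,\zeta_1;s,s')}\ud s\ud s'.
\end{multline}
We write $\Psi_{\rm edge}$ for the case $\cJ=(0,\infty)$, $\ell(s)=s$. It does not depend on $\mu$.

\begin{thm}[Edge universality]\label{thm:edge}
Let $|z_0|^2=N^{-1}\sum_ia_i$, and take $\sigma,\rho$ at $\alpha=1$. Uniformly for $\zeta_1,\zeta_2$ in compact subsets of $\mathbb C$,
\begin{align}
\lim_{N\to\infty}\frac{\cO_1(z_1)}{\sigma\rho N^{3/2}}&=\frac{e^{-2(\Re\zeta_1)^2}}{\sqrt{2\pi}}-(\Re\zeta_1)\erfc(\sqrt2\,\Re\zeta_1),\\
\lim_{N\to\infty}\frac{\cO_2(z_1,z_2)}{\sigma\rho^2N^{5/2}}&=-\Psi_{\rm edge}(\zeta_1,\zeta_2).
\end{align}
\end{thm}

\begin{rmk}
The theorems concern the means of the overlaps, as do the predictions above. We do not treat their full distribution, the macroscopic formula for $\cO_2$, or Haar orthogonal factors.
\end{rmk}

\subsection{About the proof}

We first express $\cO_1$ and $\cO_2$ through two quantities attached to a list $\lambda=(\lambda_1,\dots,\lambda_n)$ of positive numbers. One is the density $p_\lambda$ of $\sum_i\gamma_i\lambda_i$, where $\gamma$ is uniform on the standard simplex. The other is the normalized elementary symmetric polynomial $\bar e_j(\lambda)=e_j(\lambda)/\binom nj$. They enter in products. For lists $\lambda,\lambda'$ of lengths $n,n'$, such a product is the double contour integral
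\begin{equation}\label{double}
p_\lambda(q)\,\bar e_j(\lambda')=\frac{(n-1)\Gamma(j+1)\Gamma(n'-j+1)}{(2\pi i)^2\,\Gamma(n'+1)}
\int_{\tau-i\infty}^{\tau+i\infty}\!\!\ud\theta\oint\frac{\ud x}{x^{j+1}}\,
\frac{\prod_i(1+x\lambda_i')}{\prod_i(1+\theta(\lambda_i-q))}.
\end{equation}

We analyse the two factors of \eqref{double} separately by the saddle point method, in a way that resembles the analysis of Liu, Wang and Zhang \cite{LWZ} for singular values of products of Ginibre matrices. The spectral variable is parametrized so that the saddle points are explicit, and the gamma functions are handled by Stirling's formula. The contours are a vertical line and a closed curve, along which the modulus of the integrand is monotone away from the saddle points. Here the parametrization is \eqref{para}, and the saddle points are $\theta=(1-\alpha)/r$ and $x=(1-\alpha)/(\alpha r)$. The monotonicity holds factor by factor, which is why $\mu$ may be arbitrary.

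Several other ingredients have precedents. The Schur form was used for overlaps in \cite{CM}. Its comparison with the Cholesky factorization is taken from Kieburg and K\"osters \cite{KK}. Haar averages of characteristic polynomials were computed by character expansions in \cite{FK}. Integrals related to \eqref{double} occur in \cite{WF,GS}. The new algebraic step is Lemma \ref{lem:haar}, which evaluates the Haar average of two adjugates and two determinants. It reduces $\cO_2$ to a sum whose leading terms do not cancel.

Section \ref{sec:proofs} proves the theorems, assuming four lemmas that are proved in Section \ref{sec:lemmas}. Section \ref{sec:other} treats the inner edge and random singular values.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Notation and exact formulas}

Let $H$ be positive definite and let $y$ be a unit vector. Put $q=y^*Hy$ and $h=y^*H/\sqrt q$. In an orthonormal basis whose first vector is $y$,
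\begin{equation}\label{defl}
h=(\sqrt q,v),\qquad H=h^*h+(0\oplus H').
\end{equation}
Here $H'$ is the Schur complement, whose eigenvalues interlace those of $H$. We call $(H,y)\mapsto(q,v,H')$ a \emph{deflation}.

Deflate $\Sigma^2$ along the first column of $V$, and call the result $(q_1,w,S)$. Given this column, the second one is a uniform unit vector $y$ in the space on which $S$ acts. Deflate $S$ along $y$, and call the result $(q_2,w_2,B)$. Write $w=(t,w_1)$ in the basis beginning with $y$, so that $t=wy$. Now form
\[
T^{(1)}=\begin{pmatrix}z_1&w\\0&Y\end{pmatrix},\quad Y=U'S^{1/2},\qquad
T^{(2)}=\begin{pmatrix}z_1&t&w_1\\0&z_2&w_2\\0&0&Y\end{pmatrix},\quad Y=U'B^{1/2}.
\]
In each case $U'$ is an independent Haar unitary matrix. The rows above $Y$ are the rows $(\sqrt{q_1},w)$ and $(0,\sqrt{q_2},w_2)$ multiplied by independent uniform phases, which we absorb in the notation. Thus $|z_i|^2=q_i$. Put $D(z)=\det(z-Y)$.

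\begin{lem}\label{lem:schur}
For nonnegative or bounded Borel functions $f$,
\begin{align*}
\E\sum_if(z_i,O_{ii})&=\E\Big[f\big(z_1,O_{11}(T^{(1)})\big)\frac{|D(z_1)|^2}{|z_1|^{2(N-1)}}\Big],\\
\E\sum_{i\ne j}f(z_i,z_j,O_{ij})&=\E\Big[f\big(z_1,z_2,O_{12}(T^{(2)})\big)
\frac{|z_1-z_2|^2|D(z_1)D(z_2)|^2}{|z_1|^{2(N-1)}|z_2|^{2(N-2)}}\Big].
\end{align*}
On the left, the $z_i$ and $O_{ij}$ are those of $X$.
\end{lem}

\begin{proof}
Suppose first that $X$ has a bi-unitarily invariant density $P$. Let $m\in\{1,2\}$ and $c_m=\prod_{i=1}^m\pi^{N-i}/(N-i)!$. By the Jacobian of the partial Schur decomposition (see \cite{FK,Fy}), the left side is the integral of $f$ against
\[
c_m\prod_{i<j\le m}|z_i-z_j|^2\prod_{i\le m}|D(z_i)|^2\,P(T)\ud T
\]
over block triangular matrices $T$ of the above shape. On the other hand, $T^{(m)}$ is the triangular factor in the partial QR decomposition of $X$. Polar coordinates in the first $m$ columns show that its density is $c_m\prod_{i\le m}|z_i|^{2(N-i)}P(T)$. Dividing the two densities proves the claim in this case.

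Now let the law of the singular values concentrate at the given $a$. For bounded continuous $f$ both sides converge. Indeed, the eigenvalues of \eqref{model} are almost surely simple, and the weights on the right are bounded and vanish where the overlaps are undefined. Equality of the resulting measures gives the claim for Borel $f$.
\end{proof}

Put $G_i=(z_i-Y)^{-1}$. For $T^{(1)}$ we have $R_1=(1,0)^{\mathsf T}$ and $L_1=(1,wG_1)$. For $T^{(2)}$, with $b=t/(z_1-z_2)$, we have
\[
R_1=(1,0,0)^{\mathsf T},\quad R_2=(-b,1,0)^{\mathsf T},\quad L_1=(1,b,(w_1+bw_2)G_1),\quad L_2=(0,1,w_2G_2).
\]
Therefore, in the respective cases,
\begin{equation}\label{overlaps}
O_{11}=1+wG_1G_1^*w^*,\qquad
|z_1-z_2|^2O_{12}=-|t|^2-\big(|t|^2w_2+(z_1-z_2)\bar t\,w_1\big)G_1G_2^*w_2^*.
\end{equation}

We next average over $U'$. For an $n\times n$ matrix $Y$, let $e_j(Y)$ be the $j$th elementary symmetric polynomial of its eigenvalues, and let $A_i(Y)=\sum_{p=0}^i(-1)^pe_{i-p}(Y)Y^p$. Then
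\[
D(z)=\sum_j(-1)^jz^{n-j}e_j(Y),\qquad\adj(z-Y)=\sum_i(-1)^iz^{n-1-i}A_i(Y).
\]
Put $F_{i,j}=A_ie_j$, with the convention that terms having a negative index vanish. For $k\ge l\ge0$ we always write $d=k-l$. The function
\[
\chi_{k,l}=e_ke_l-e_{k+1}e_{l-1}
\]
is the character of the representation of $GL_n$ whose Young diagram has columns of lengths $k$ and $l$. Let $\dim_{k,l}$ be its dimension. Define matrix polynomials $\varphi^\pm_{k,l}$ by
\begin{equation}\label{phi}
\begin{aligned}
(d+1)\varphi^+_{k,l}&=F_{k,l}-F_{k+1,l-1}+\frac{F_{k+1,l-1}-F_{l-1,k+1}}{d+2},\\
(d+1)\varphi^-_{k,l}&=F_{l,k}-F_{l-1,k+1}-\frac{F_{k,l}-F_{l,k}}{d}\qquad(d\ge1).
\end{aligned}
\end{equation}
Terms containing $\varphi^-_{k,k}$ are omitted throughout. Set $h^+_{k,l}=(k+2)/(d+2)$ and $h^-_{k,l}=(l+1)/d$.

\begin{lem}\label{lem:haar}
For $i,j\ge0$,
\begin{equation}\label{expand}
F_{i,j}=\sum_{\substack{k+l=i+j\\0\le l\le i\le k}}\big[(i-l+1)\varphi^+_{k,l}+(k-i)\varphi^-_{k,l}\big].
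\end{equation}
Let $Y=U'B^{1/2}$ with $U'$ Haar unitary, and let $k\le n$. Then
\begin{equation}\label{orth}
\E\big[\varphi^\pm_{k,l}(Y)\varphi^\pm_{k,l}(Y)^*\big]=\frac{h^\pm_{k,l}}{\dim_{k,l}}\,\varphi^\pm_{k,l}(B).
\end{equation}
The corresponding average vanishes if the two factors have different indices or different signs.
\end{lem}

Write $\omega_j(B)=A_j(B)/e_j(B)$. If $B$ has eigenvalues $\lambda_i$, then $\omega_j(B)$ has eigenvalues $e_j(\lambda\setminus\lambda_i)/e_j(\lambda)$. Hence $0\le\omega_j(B)\le1$.

Let $\E_1$ be the expectation over the first deflation conditioned on $q_1=|z_1|^2$. Let $\E_2$ be the expectation over the second one conditioned on $q_2=|z_2|^2$. Explicitly, the squared coordinates of the unit vector in the eigenbasis are uniform on a slice of the simplex, and the phases are independent and uniform.

Since $A_j=(j+1)\varphi^+_{j,0}$, Lemmas \ref{lem:schur} and \ref{lem:haar} give, with $n=N-1$,
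\begin{equation}\label{O1}
\cO_1(z_1)=\frac{p_a(|z_1|^2)}{\pi}\,\E_1\sum_{j=0}^n\frac{\bar e_j(S)}{|z_1|^{2j}}
\Big(1+\frac{j+1}{|z_1|^2}\,w\,\omega_j(S)\,w^*\Big).
\end{equation}
With $n=N-2$, they give
\begin{equation}\label{O2}
\cO_2(z_1,z_2)=-\frac{p_a(|z_1|^2)}{\pi^2|z_1|^2}\,\E_1\Big[p_S(|z_2|^2)\,
\E_2\Big[|t|^2\cD+\big(|t|^2w_2+(z_1-z_2)\bar t\,w_1\big)\cK w_2^*\Big]\Big].
\end{equation}
Here $\cD$ and $\cK$ are the $U'$-averages of $|D(z_1)D(z_2)|^2$ and $|D(z_1)D(z_2)|^2G_1G_2^*$, both divided by $|z_1z_2|^{2n}$. Character orthogonality and Lemma \ref{lem:haar} yield
\begin{align}
\cD&=\sum_{n\ge k\ge l\ge0}|C^0_{k,l}(z_1,z_2)|^2\,\frac{\chi_{k,l}(B)}{\dim_{k,l}},\label{Dsum}\\
\cK&=\frac1{z_1\bar z_2}\sum_{n\ge k\ge l\ge0}\ \sum_\pm h^\pm_{k,l}\,
C^\pm_{k,l}(z_1,z_2)\,\overline{C^\pm_{k,l}(z_2,z_1)}\,\frac{\varphi^\pm_{k,l}(B)}{\dim_{k,l}}.\label{Ksum}
\end{align}
The scalars $C^0_{k,l}$, $C^+_{k,l}$, $C^-_{k,l}$ are the sums of $z_1^{-i}z_2^{-(k+l-i)}$ over $l\le i\le k$, with weights $1$, $i-l+1$ and $k-i$, respectively.

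\subsection{Saddle point estimates}

We treat the bulk and the edge together. Let $r_N$ be the function \eqref{para} for $\mu_N$. It converges to $r(\cdot)$, together with its derivatives, on compact subsets of $(\mu(\{0\}),1]$.

From now on $r=|z_0|^2$, and $\alpha$ is determined by $r_N(\alpha)=r$. Thus $\alpha$ converges to its value in the theorem, and $\alpha=1$ at the edge. The constants $\sigma$ and $\Xi$ keep their limiting values. Put
\begin{gather*}
\tau=\frac{1-\alpha}r,\qquad g(x)=\frac1{\alpha+\tau x},\qquad\Pi(\lambda)=\prod_i(\alpha+\tau\lambda_i),\\
\kappa=1+\alpha(1-\alpha)\sigma^2,\qquad j_0=N(1-\alpha),\qquad s_j=\frac{\sigma(j-j_0)}{\sqrt N}.
\end{gather*}
The two regimes differ only through the following data:
\[
\begin{array}{llll}
\text{bulk:}&\cJ=\mathbb R,&\ell(s)=1,&\Lambda=N(1-\alpha),\\
\text{edge:}&\cJ=(0,\infty),&\ell(s)=s,&\Lambda=\sqrt N/\sigma.
\end{array}
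\]
In both, $j+1=\Lambda(\ell(s_j)+o(1))$ for bounded $s_j$, and $j+2\le C\Lambda(1+|s_j|)$ for all $j\ge0$.

Call a list $\lambda$ in $(0,K]$ \emph{admissible} if its counting function differs from that of $a$ by at most $4$ everywhere. Then $\sum\psi(\lambda_i)=\sum\psi(a_i)+O(1)$ for every $\psi$ with bounded $C^1$ norm. In particular, $\Pi(\lambda)/\Pi(a)$ is bounded above and below. The spectra of $S$ and $B$ are admissible by interlacing.

All error terms below are uniform over admissible lists and over bounded $\zeta_1,\zeta_2$. For matrices they refer to the operator norm.

\begin{lem}\label{lem:line}
For admissible $\lambda$ and $z=z_0e^{\sigma\zeta/\sqrt N}$,
\[
p_\lambda(|z|^2)=\frac1{r\sigma}\sqrt{\frac{N\kappa}{2\pi}}\;\Big(\frac{|z|^2}r\Big)^{j_0}
\frac{e^{-2(\Re\zeta)^2}}{\Pi(\lambda)}\,(1+o(1)).
\]
\end{lem}

\begin{lem}\label{lem:circle}
Let $B$ have admissible spectrum, and write $\bar e_j=\bar e_j(B)$.

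{\rm(a)} For all $j$ we have $\bar e_j\le C\,\Pi(B)r^je^{-cs_j^2}$. For bounded $s_j$,
\[
\bar e_j=\sqrt\kappa\,\Pi(B)\,r^je^{-s_j^2/2}(1+o(1)),\qquad\omega_j(B)=\alpha g(B)+o(1).
\]

{\rm(b)} The quantities $\chi_{k,l}(B)/\dim_{k,l}$ and $(d+1)\|\varphi^\pm_{k,l}(B)\|/\dim_{k,l}$ are at most $CN\bar e_k\bar e_l$. For some $\epsilon>0$, they are at most $C\bar e_k\bar e_l$ when $|k-j_0|,|l-j_0|\le\epsilon N$. If $s_k,s_l$ are bounded and $d\to\infty$, then
\[
\frac{(d+1)\varphi^\pm_{k,l}(B)}{\dim_{k,l}}=\kappa\,\bar e_k\bar e_l\big(\alpha g(B)+o(1)\big).
\]
\end{lem}

\begin{lem}\label{lem:defl}
Let $H$ be $\Sigma^2$ or $S$, and let $y$ be a uniform unit vector conditioned on $y^*Hy=|z|^2$, with $z$ as in Lemma \ref{lem:line}. Let $\gamma_i=|y_i|^2$ in the eigenbasis of $H$.

{\rm(a)} For every row vector $u$,
\[
N\,\E|uy|^2=u\,g(H)\,u^*(1+o(1)),\qquad N^2\,\E\Big(\sum_i|u_i|^2\gamma_i\Big)^2\le C\|u\|^4.
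\]

{\rm(b)} The quantities $v\,g(H')\,v^*$ and $\Pi(H')/\Pi(H)$ are bounded and depend on $y$ only through $\gamma$. In probability, uniformly in $H$,
\[
v\,g(H')\,v^*-r\sigma^2\to0,\qquad\Pi(H')/\Pi(H)-\kappa^{-1}\to0.
\]

{\rm(c)} If $u=(uy,u')$ in the basis of \eqref{defl}, then $\E|u'g(H')v^*|^2\le C\|u\|^2/N$.
\end{lem}

\subsection{The diagonal overlap}

We have $|z_1|^{-2j}=r^{-j}(|z_1|^2/r)^{-j_0}e^{-2s_j\Re\zeta_1}$. Insert Lemmas \ref{lem:line} and \ref{lem:circle}(a) into \eqref{O1}. The powers of $r$ and of $|z_1|^2/r$ cancel. What remains is a Riemann sum in $s_j$ of mesh $\sigma/\sqrt N$, with a Gaussian majorant. The term $1$ in \eqref{O1} is negligible because $\Lambda\to\infty$. Hence
\[
\cO_1(z_1)=\frac{N\alpha\Lambda}{\pi r^2\sigma^2}\bigg(\E_1\Big[\frac{\kappa\,\Pi(S)}{\Pi(a)}\,w\,g(S)\,w^*\Big]
\int_\cJ\ell(s)\frac{e^{-(s+2\Re\zeta_1)^2/2}}{\sqrt{2\pi}}\ud s+o(1)\bigg).
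\]
By Lemma \ref{lem:defl}(b), the expectation is $r\sigma^2+o(1)$. In the bulk the integral is $1$. At the edge it is the limit in Theorem \ref{thm:edge}. This proves the first assertion of both theorems.

\subsection{The off-diagonal overlap}

\subsubsection{Evaluation of $\cK$ and $\cD$}

Let $\mathcal Z=(|z_1z_2|^2/r^2)^{j_0}$ and $\Psi=\Psi_{\cJ,\ell}(\zeta_1,\zeta_2)$. For $i+i'=k+l$,
\[
z_1^{-i}z_2^{-i'}=z_0^{-(k+l)}e^{-\sigma j_0(\zeta_1+\zeta_2)/\sqrt N}e^{-\zeta_1s_i-\zeta_2s_{i'}}.
\]
Remove the first two factors on the right, which do not depend on $i$. If $s_k,s_l$ are bounded and $d\to\infty$, the sums $C^+_{k,l}$ and $C^-_{k,l}$ then become
\[
d^2\big(I(\zeta_1,\zeta_2;s_k,s_l)+o(1)\big)\quad\text{and}\quad d^2\big(I(\zeta_1,\zeta_2;s_l,s_k)+o(1)\big).
\]
In all cases they are at most $(d+1)^2e^{C(|s_k|+|s_l|)}$ in modulus. In each term of \eqref{Ksum}, the removed factors multiply to $r^{-(k+l)}/\mathcal Z$.

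By Lemma \ref{lem:circle}, the terms of \eqref{Ksum} with an index farther than $\epsilon N$ from $j_0$ make an exponentially small contribution. After multiplication by $\mathcal Z$, the other terms are bounded by
\[
C\,\Pi(B)^2\Lambda N\,e^{-c(s_k^2+s_l^2)}.
\]
Dominated convergence therefore applies. We have $h^+_{k,l}=\Lambda(\ell(s_k)+o(1))/d$ and $h^-_{k,l}=\Lambda(\ell(s_l)+o(1))/d$, while $d^2=N(s_k-s_l)^2/\sigma^2$. The terms with sign $+$ give the part $s>s'$ of the integral \eqref{Psi}, and those with sign $-$ give the part $s<s'$. We obtain
\begin{equation}\label{Kasym}
\mathcal Z\,\cK=\frac{2\pi\kappa^2\alpha\Lambda N^2}{r\sigma^4}\,\Pi(B)^2\,e^{2(\Re\zeta_1)^2+2(\Re\zeta_2)^2}\big(\Psi\,g(B)+o(1)\big).
\end{equation}
The same bounds applied to \eqref{Dsum} give
\begin{equation}\label{Dasym}
\mathcal Z\,\cD\le CN^2\,\Pi(B)^2.
\end{equation}

\subsubsection{The average over the deflations}

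The vectors $w,w_1,w_2$ have norm at most $\sqrt K$. Lemma \ref{lem:defl}(a) gives $\E_2|t|^2=O(N^{-1})$, and $|z_1-z_2|=O(N^{-1/2})$. Hence
\[
\E_2\big\||t|^2w_2+(z_1-z_2)\bar t\,w_1\big\|=O(N^{-1}).
\]
So the error in \eqref{Kasym} may be discarded in \eqref{O2}. The term $|t|^2\cD$ may be discarded too, by \eqref{Dasym} and $\Lambda\to\infty$. Finally, Lemma \ref{lem:defl}(c) and the Cauchy--Schwarz inequality give
\[
\E_2\big|(z_1-z_2)\,\bar t\,w_1g(B)w_2^*\big|=O(N^{-3/2}).
\]
Applying Lemma \ref{lem:line} to $p_a$ and $p_S$, we are left with
\begin{equation}\label{almost}
\cO_2(z_1,z_2)=-\frac{N^2\alpha\Lambda}{\pi^2r^4\sigma^6}\Big(\Psi\;\E_1\E_2\big[N|t|^2\,Q\big]+o(1)\Big),\qquad
Q=\frac{\kappa^3\,\Pi(B)^2}{\Pi(a)\Pi(S)}\,w_2g(B)w_2^*.
\end{equation}

By Lemma \ref{lem:defl}(b), applied to both deflations, $Q$ is bounded and $Q-r\sigma^2\to0$ in probability. Moreover, $Q$ does not depend on the phases of $y$. Averaging over these phases replaces $N|t|^2$ by $N\sum_i|w^{(i)}|^2\gamma_i$, where $w^{(i)}$ are the coordinates of $w$ in the eigenbasis of $S$. This sum is bounded in $L^2$ by Lemma \ref{lem:defl}(a). Consequently
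\[
\E_1\E_2\big[N|t|^2Q\big]=r\sigma^2\,\E_1\big[w\,g(S)\,w^*\big]+o(1)=r^2\sigma^4+o(1),
\]
and \eqref{almost} becomes
\begin{equation}\label{final}
\cO_2(z_1,z_2)=-N^2\rho^2\sigma^2\alpha\Lambda\,\big(\Psi+o(1)\big).
\end{equation}
At the edge $\sigma^2\alpha\Lambda=\sigma\sqrt N$. This completes the proof of Theorem \ref{thm:edge}.

\subsubsection{Evaluation of $\Psi$ in the bulk}

Let $\zeta=\zeta_1-\zeta_2$ and $x=-|\zeta|^2$. By continuity we may assume $\zeta\ne0$. In \eqref{Psi}, with $\cJ=\mathbb R$ and $\ell=1$, change variables to $(s+s')/2$ and $s-s'$. Both integrals are Gaussian, and we find
\[
\Psi=e^{-(\Re\zeta)^2}\int_0^1\!\!\int_0^1uu'f''(\theta)\ud u\ud u',\qquad
f(\theta)=e^{\theta^2},\quad\theta=\zeta(u-\tfrac12)-\bar\zeta(u'-\tfrac12).
\]
Let $G(\theta)=\theta\int_0^\theta f-\frac12f(\theta)$. This function is even, and it satisfies $G''=f$ and $2\theta G'-2G=f$. At the corners of the square, $\theta$ takes the values $\pm\theta_1$ and $\pm\theta_2$, where $\theta_1=i\,\Im\zeta$ and $\theta_2=\Re\zeta$. Since $\partial_u\partial_{u'}f(\theta)=xf''(\theta)$, integration by parts in each variable gives
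\begin{align*}
x\iint uu'f''(\theta)\ud u\ud u'
&=f(\theta_1)-\frac{2\theta_1G'(\theta_1)-2\theta_2G'(\theta_2)}x+\frac{2G(\theta_1)-2G(\theta_2)}x\\
&=f(\theta_1)-\frac{f(\theta_1)-f(\theta_2)}x.
\end{align*}
As $\theta_1^2-\theta_2^2=x$, it follows that $\Psi=(1-(1-x)e^x)/x^2$. Together with \eqref{final} and $\rho\sigma^2=1/(\pi r)$, this proves Theorem \ref{thm:bulk}.

\section{Contour estimates and proofs of Lemmas \ref{lem:haar}--\ref{lem:defl}}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:haar}}

Let $\nu$ be the diagram with columns $k,l$, and let $\pi_\nu$ be the corresponding representation of $GL_n$. Let $\eta^+$ and $\eta^-$ be the diagrams with columns $(k+1,l)$ and $(k,l+1)$. Denote by $P^\pm$ the orthogonal projection of $\pi_\nu\otimes\mathbb C^n$ onto its component $\pi_{\eta^\pm}$. Taking the partial trace over $\pi_\nu$, define
\[
\Phi^\pm_{k,l}(Y)=\Tr_{\pi_\nu}\big[P^\pm(\pi_\nu(Y)\otimes1)\big].
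\]

\paragraph{Orthogonality.}
Write a projection $P$ on $\pi_\nu\otimes\mathbb C^n$ in blocks $P_{ij}\in\mathrm{End}(\pi_\nu)$, with $1\le i,j\le n$. For two such projections, Schur orthogonality gives
\[
\sum_m\E\Big[\Tr\big(P_{im}\pi_\nu(Y)\big)\,\overline{\Tr\big(P'_{jm}\pi_\nu(Y)\big)}\Big]
=\frac{\Tr\big((PP')_{ij}\,\pi_\nu(B)\big)}{\dim\pi_\nu}.
\]
The average vanishes for two different diagrams $\nu$. Thus the $\Phi^\pm_{k,l}(Y)$ are orthogonal, and $\E[\Phi^\pm_{k,l}(Y)\Phi^\pm_{k,l}(Y)^*]=\Phi^\pm_{k,l}(B)/\dim_{k,l}$. It remains to prove \eqref{expand} and the identity $\varphi^\pm_{k,l}=h^\pm_{k,l}\Phi^\pm_{k,l}$.

\paragraph{The expansion.}
Put $m=i+j$. In the group algebra of $\mathfrak S_{m+1}$, let $\mathcal A$ be the product of the antisymmetrizing projections on the sets $\{1,\dots,i,m+1\}$ and $\{i+1,\dots,m\}$. The derivative of $e_{i+1}$ at $Y$ in the direction $Z$ is $\Tr(A_i(Y)Z)$. Hence
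\[
F_{i,j}(Y)=(i+1)\Tr_{1,\dots,m}\big[\mathcal A\,(Y^{\otimes m}\otimes1)\big].
\]
This expression is unchanged if $\mathcal A$ is averaged over conjugation by $\mathfrak S_m$.

We use the following standard facts; see \cite{OV} for the last two.
\begin{itemize}
\item By Young's rule, $\mathcal A$ acts on the irreducible $\mathfrak S_{m+1}$-module $\eta$ as a projection of rank one if $\eta$ has columns $k'\ge l'\ge0$ with $l'\le\min(i+1,j)$. Otherwise it acts as zero.
\item The restriction of $\eta$ to $\mathfrak S_m$ is multiplicity free, with one component $\nu$ for each removable box.
\item The element $J=\sum_{p\le m}(p\ \,m+1)$ acts on the component $\nu$ by the content of the removed box. The sum of all transpositions acts on $\eta$ by the sum of all contents.
\end{itemize}
Let $\psi$ be a unit vector in the range of $\mathcal A$ on $\eta$, and let $\psi_\nu$ be its component in $\nu$. By Schur's lemma, the averaged element acts on $\nu\subset\eta$ as the scalar $\|\psi_\nu\|^2$ divided by the dimension of the module $\nu$. By Schur--Weyl duality, the coefficient in $F_{i,j}$ of the function $\Phi$ attached to $(\nu,\eta)$ is therefore $(i+1)\|\psi_\nu\|^2$.

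Let $\beta$ be the value of $\|\psi_\nu\|^2$ for removal from the first column. The value for the second column is then $1-\beta$. All transpositions joining the two sets have the same expectation $\beta'$ in the state $\psi$, and those inside a set act as $-1$. Taking the expectations of $J$ and of the sum of all transpositions gives
\begin{align*}
\beta(1-k')+(1-\beta)(2-l')&=-i+j\beta',\\
-\tbinom{k'}2-\tbinom{l'}2+l'&=-\tbinom{i+1}2-\tbinom j2+(i+1)j\beta'.
\end{align*}
Eliminating $j\beta'$ and using $k'+l'=i+j+1$, we get
\[
(i+1)\beta=\frac{(k'+1)(i+1-l')}{k'-l'+1},\qquad(i+1)(1-\beta)=\frac{l'(k'-i)}{k'-l'+1}.
\]
For $(k',l')=(k+1,l)$, the first number is $(i-l+1)h^+_{k,l}$. For $(k',l')=(k,l+1)$, the second is $(k-i)h^-_{k,l}$. So \eqref{expand} holds with $\tilde\varphi^\pm=h^\pm\Phi^\pm$ in place of $\varphi^\pm$.

\paragraph{Inversion.}
Put $\Delta_{k,l}=\sum_{p\ge0}(\tilde\varphi^+_{k+p,l-p}-\tilde\varphi^-_{k+p,l-p})$. The expansion just proved gives
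\begin{align*}
F_{k,l}-F_{l,k}&=d\,\Delta_{k,l},\\
F_{k,l}-F_{k+1,l-1}&=(d+1)\tilde\varphi^+_{k,l}-\Delta_{k+1,l-1},\\
F_{l,k}-F_{l-1,k+1}&=(d+1)\tilde\varphi^-_{k,l}+\Delta_{k,l}.
\end{align*}
Comparison with \eqref{phi} shows that $\tilde\varphi^\pm=\varphi^\pm$. \qed

\subsection{The vertical line: proof of Lemma \ref{lem:line}}

Put $\xi(x)=(x-r)g(x)$. Then
\begin{equation}\label{xi}
g=1-\tau\xi,\qquad xg(x)=r+\alpha\xi(x),\qquad\sum_i\xi(a_i)=0,\qquad\frac1N\sum_i\xi(a_i)^2\to\Xi.
\end{equation}
By \eqref{sigma}, we also have $\Xi=r^2\sigma^2/\kappa+o(1)$.

Let $E_1,\dots,E_n$ be independent standard exponential variables. Their sum is independent of their normalized values, and its reciprocal has mean $1/(n-1)$. So the density of $\sum_iE_i(\lambda_i-q)$ at $0$ is $p_\lambda(q)/(n-1)$. Laplace inversion gives
\[
p_\lambda(q)=\frac{n-1}{2\pi i}\int_{\tau-i\infty}^{\tau+i\infty}e^{-f(\theta,q)}\ud\theta,\qquad
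f(\theta,q)=\sum_i\log\big(1+\theta(\lambda_i-q)\big).
\]
We take $q=|z|^2=r+\delta$, so that $\delta=O(N^{-1/2})$. The line is allowed because $1-\tau q$ is bounded below by a positive constant.

On this line,
\[
|1+(\tau+iu)(\lambda_i-q)|^2=(1+\tau(\lambda_i-q))^2+u^2(\lambda_i-q)^2,
\]
which increases with $|u|$. Since $\mu$ is not a point mass, at least $cN$ of the $\lambda_i$ satisfy $|\lambda_i-q|\ge c$. Hence
\begin{equation}\label{decay}
|e^{-f(\tau+iu,q)}|\le e^{-f(\tau,q)}(1+cu^2)^{-cN}.
\end{equation}

Put $\Gamma_0=1+\tau^2\Xi$. By \eqref{xi} and admissibility, at $(\tau,r)$ we have $e^f=\Pi(\lambda)$, $f_\theta=O(1)$ and $f_q=-\tau N+O(1)$. The second derivatives there are
\[
f_{\theta\theta}=-N\Xi+o(N),\qquad f_{\theta q}=-N\Gamma_0+o(N),\qquad f_{qq}=-N\tau^2\Gamma_0+o(N),
\]
and the third derivatives are $O(N)$ nearby. Rescale $u$ by $N^{-1/2}$ and use \eqref{decay} for dominated convergence. The resulting Gaussian integral gives
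\[
p_\lambda(q)=\sqrt{\frac N{2\pi\Xi}}\,\frac1{\Pi(\lambda)}\exp\Big(N\tau\delta-\frac{N\Gamma_0\delta^2}{2\Xi}\Big)(1+o(1)).
\]
Finally, let $L=\log(q/r)=2\sigma\Re\zeta/\sqrt N$. The exponent equals
\[
j_0L-\frac{NL^2}2\Big(\frac{r^2}\Xi-\alpha(1-\alpha)\Big)+o(1)=j_0L-2(\Re\zeta)^2+o(1),
\]
by \eqref{sigma}. \qed

\subsection{The circle: proof of Lemma \ref{lem:circle}}

Let $\lambda$ be the spectrum of $B$ and let $n$ be its length.

\paragraph{Ratios.}
The first step is a form of Darroch's argument \cite{Da}. Put $x_j=e_{j-1}(\lambda)/e_j(\lambda)$, and let $x_{j,i}$ be the same ratio with $\lambda_i$ removed. By Newton's inequalities, $x_{j,i}$ increases with $j$. The identity $e_j(\lambda)=e_j(\lambda\setminus\lambda_i)+\lambda_ie_{j-1}(\lambda\setminus\lambda_i)$ then gives $x_j\le x_{j,i}\le x_{j+1}$. It also shows that the eigenvalues of $\omega_j(B)$ are $\omega_{j,i}=(1+\lambda_ix_{j,i})^{-1}$. Counting monomials gives
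\begin{equation}\label{count}
\sum_i(1-\omega_{j,i})=j,\qquad\frac{\bar e_{j+1}}{\bar e_j}=\frac{\sum_i\lambda_i\omega_{j,i}}{\sum_i\omega_{j,i}}.
\end{equation}

Let $x_j^*\ge0$ solve the saddle point equation $\sum_ix\lambda_i/(1+x\lambda_i)=j$. The first identity in \eqref{count} implies $x_j\le x_j^*\le x_{j+1}$. Hence $x^*_{j-1}\le x_{j,i}\le x^*_{j+1}$, with $x^*_{-1}=0$.

Now restrict to the window $|j-j_0|\le2\epsilon N$, $j\ge0$, with $\epsilon$ small, and put $\beta=1-j/N$. For the list $a$, the saddle point is $x(\beta)=(1-\beta)/(\beta r_N(\beta))$, by \eqref{para}. The left side of the saddle point equation has derivative at least $cN$ on bounded intervals. By admissibility, $x_{j,i}=x(\beta)+O(1/N)$. Together with \eqref{count}, this gives in the window
\begin{equation}\label{ratio}
\omega_j(B)=(1+x(\beta)B)^{-1}+O(1/N),\qquad\frac{\bar e_{j+1}}{\bar e_j}=r_N(\beta)+O(1/N).
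\end{equation}

\paragraph{Proof of (a).}
Since $x(\alpha)=\tau/\alpha$, the assertion on $\omega_j$ follows from \eqref{ratio}. Next we show that
\begin{equation}\label{anchor}
\bar e_j=\sqrt\kappa\,\Pi(B)\,r^j(1+o(1))\qquad\text{for }j=\lfloor j_0\rfloor.
\end{equation}
At the edge this says $1=1$. In the bulk, write
\[
e_j=\frac1{2\pi i}\oint\prod_i(1+x\lambda_i)\frac{\ud x}{x^{j+1}}
\]
over the circle $x=(\tau/\alpha)e^{i\phi}$. Put $b_i=\alpha g(\lambda_i)$. By \eqref{xi},
\[
\sum_i(1-b_i)=j+O(1),\qquad\sum_ib_i(1-b_i)=\frac{N\alpha(1-\alpha)}\kappa+o(N).
\]
The modulus of the $i$th factor, divided by its value at $\phi=0$, is $(1-2b_i(1-b_i)(1-\cos\phi))^{1/2}$. This decreases with $|\phi|$, and the product is at most $e^{-cN\phi^2}$. The saddle point method gives
\[
e_j=\alpha^{-n}\,\Pi(B)\Big(\frac\alpha\tau\Big)^j\Big(\frac\kappa{2\pi N\alpha(1-\alpha)}\Big)^{1/2}(1+o(1)).
\]
By Stirling's formula, $\binom nj\sim\alpha^{j-n}(1-\alpha)^{-j}(2\pi N\alpha(1-\alpha))^{-1/2}$. Dividing proves \eqref{anchor}.

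The derivative of $\log r_N$ is bounded below in the window, and it tends to $\sigma^2$ at $\alpha$. Multiplying the ratios in \eqref{ratio}, starting from \eqref{anchor}, gives the asymptotics of $\bar e_j$ and the Gaussian bound in the window. Outside the window the bound persists, because $\bar e_{j+1}/\bar e_j$ decreases in $j$ and $|j-j_0|=O(N)$.

\paragraph{Proof of (b).}
We have
\begin{equation}\label{dim}
\frac{\binom nk\binom nl}{\dim_{k,l}}=\frac{(k+1)(n-l+1)}{(n+1)(d+1)}\le\frac{n+1}{d+1}.
\end{equation}
Also $F_{i,j}(B)=e_ie_j\,\omega_i(B)$ and $e_{k+1}e_{l-1}\le e_ke_l$. Thus $\chi_{k,l}(B)$ and $(d+1)\|\varphi^\pm_{k,l}(B)\|$ are at most $4e_ke_l$, which gives the first bound.

In the window, \eqref{ratio} gives $\omega_i-\omega_j=O((|i-j|+1)/N)$. Substitution in \eqref{phi} yields
\[
(d+1)\varphi^+_{k,l}=\chi_{k,l}\,\omega_k+O(e_ke_l/N),\qquad(d+1)\varphi^-_{k,l}=\chi_{k,l}\,\omega_l+O(e_ke_l/N).
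\]
After division by $\dim_{k,l}$, the errors are $O(\bar e_k\bar e_l/(d+1))$, by \eqref{dim}. Finally, there is the exact identity
\[
\frac{\chi_{k,l}}{\dim_{k,l}}=\bar e_k\bar e_l\bigg[1+\frac{(n-k)\,l}{(n+1)(d+1)}
\Big(1-\frac{\bar e_{k+1}\bar e_{l-1}}{\bar e_k\bar e_l}\Big)\bigg].
\]
By \eqref{ratio}, the last parenthesis is $O((d+1)/N)$ in the window when $l\ge1$. It is $\sigma^2(d+1)(1+o(1))/N$ when in addition $s_k,s_l$ are bounded and $d\to\infty$. So the square bracket is bounded, and in the latter case it is $\kappa+o(1)$. \qed

\subsection{Proof of Lemma \ref{lem:defl}}

Let $\lambda$ be the spectrum of $H$, of length $n$, and put $q=|z|^2$. Weighting the uniform law on the simplex by $\gamma_i$ has the same effect on $\sum_j\gamma_j\lambda_j$ as repeating the entry $\lambda_i$. Hence the conditional moments are
\[
\E\gamma_i=\frac{p_{\lambda\cup\lambda_i}(q)}{n\,p_\lambda(q)},\qquad
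\E\gamma_i\gamma_j=\frac{(1+\delta_{ij})\,p_{\lambda\cup\lambda_i\cup\lambda_j}(q)}{n(n+1)\,p_\lambda(q)}.
\]
The enlarged lists are admissible. By Lemma \ref{lem:line}, uniformly in $i$ and $j$,
\begin{equation}\label{mom}
\E\gamma_i=\frac{g(\lambda_i)}N(1+o(1)),\qquad
\E\gamma_i\gamma_j=\frac{(1+\delta_{ij})g(\lambda_i)g(\lambda_j)}{N^2}(1+o(1)).
\end{equation}
Since the phases of $y$ are independent and uniform, this proves (a).

Put $M=v\,g(H')\,v^*$ and $M_1=h\,g(0\oplus H')\,h^*=q/\alpha+M$. Both are bounded, since $\|h\|^2\le K$. The formulas for rank one perturbations, applied to \eqref{defl}, give
\begin{equation}\label{SM}
g(0\oplus H')h^*=(1+\tau M_1)\,g(H)h^*,\qquad\Pi(H)=\alpha\,\Pi(H')(1+\tau M_1).
\end{equation}
Therefore $M_1=L/(1-\tau L)$, where
\[
L=h\,g(H)\,h^*=\frac1q\sum_i\gamma_i\lambda_i^2g(\lambda_i),
\]
and $1-\tau L$ is bounded away from zero. By \eqref{mom} and \eqref{xi}, $L=r+\alpha^2\Xi/r+o(1)$ in $L^2$. It follows that, in probability,
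\[
M=\frac\Xi{r-\alpha\tau\Xi}+o(1)=r\sigma^2+o(1),\qquad
\frac{\Pi(H)}{\Pi(H')}=\alpha+\tau q+\alpha\tau M=\kappa+o(1).
\]
This proves (b).

Multiplying the first identity in \eqref{SM} by $u$ gives
\[
u'g(H')v^*=\frac{1+\tau M_1}{\sqrt q}\,u\,g(H)Hy-\frac{\sqrt q}\alpha\,uy.
\]
Part (a), applied to the vectors $u\,g(H)H$ and $u$, now proves (c). \qed

\section{Bulk and edge universality in other invariant models}\label{sec:other}

\subsection{The inner edge}

Suppose also that $a_i\ge1/K$. Then $X^{-1}$ is again of the form \eqref{model}, and it has the same overlaps as $X$. Applying Theorem \ref{thm:edge} to it gives the following.

\begin{thm}[Inner edge universality]
Let $|z_0|^{-2}=N^{-1}\sum_ia_i^{-1}$. Put
\[
\sigma^2=\frac{\int a^{-2}\ud\mu}{(\int a^{-1}\ud\mu)^2}-1,\qquad\rho=\frac1{\pi\sigma^2}\int a^{-1}\ud\mu,\qquad
z_i=z_0\exp(-\sigma\zeta_i/\sqrt N).
\]
Then both limits of Theorem \ref{thm:edge} hold.
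\end{thm}

\subsection{Random singular values}

Now let $X$ be any almost surely invertible matrix whose law is invariant under left and right unitary multiplication. The empirical measure $\mu_N$ of its squared singular values is then random. Call events \emph{negligible} if their probability is $O(N^{-p})$ for every $p$.

\begin{thm}\label{thm:random}
Suppose that $\E\|X\|^4$ grows at most polynomially in $N$. Suppose also that there are a constant $K$ and a probability measure $\mu$, not a point mass, with the following property: the event $\|X\|^2>K$ is negligible, and so is the event that $\mu_N$ is at L\'evy distance more than $\epsilon$ from $\mu$, for each $\epsilon>0$. Then the limits of Theorem \ref{thm:bulk} hold after integration against any continuous compactly supported function of the local coordinates.

The limits of Theorem \ref{thm:edge} hold in the same sense for a deterministic $z_0=z_0(N)$, provided that $|N^{-1}\Tr X^*X-|z_0|^2|>\epsilon N^{-1/2}$ is negligible for each $\epsilon>0$.
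\end{thm}

\begin{proof}
Given its singular values, $X$ has the form \eqref{model}. Fix a large $p$. We may let $\epsilon=\epsilon_N$ tend to zero so slowly that the exceptional events still have probability $O(N^{-p})$. Theorems \ref{thm:bulk} and \ref{thm:edge} hold along every sequence of singular values outside these events, and hence uniformly outside them. At the edge, the centre moves by $o(1)$ in the local coordinates.

It remains to bound the exceptional contribution. The computation leading to \eqref{O1} is valid for all positive singular values. Since $0\le\omega_j\le1$ and $\|w\|\le\|X\|$, it gives
\[
\E\Big[\sum_iO_{ii}\mathbf 1_{|z_i|\ge c}\,\Big|\,\Sigma\Big]\le N\big(1+N\|X\|^2/c^2\big).
\]
Moreover, $|O_{ij}|\le(O_{ii}+O_{jj})/2$. By the Cauchy--Schwarz inequality, the exceptional events contribute $O(N^{C-p/2})$, with $C$ independent of $p$. Taking $p$ large finishes the proof.
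\end{proof}

\begin{rmk}
Consider a product of a fixed number $m$ of independent complex Ginibre matrices with entries of variance $1/N$. It satisfies the hypotheses of Theorem \ref{thm:random}, by Gaussian concentration. Here $\mu$ is the Fuss--Catalan law, $r(\alpha)=\alpha^m$ and $\sigma^2=m/\alpha$. The limit of $N^{-2}\cO_1(z)$ is therefore $|z|^{2/m-2}(1-|z|^{2/m})/\pi$, in agreement with \cite{BNST}. The case $m=1$ shows that $\Psi_{\rm edge}$ describes the Ginibre edge limit, which was computed in another form in \cite{ATTZ}.
\end{rmk}

\end{document}
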